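\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The B\'ar\'any--Katchalski--Pach conjecture for symmetric bodies]{The diameter conjecture of B\'ar\'any, Katchalski and Pach for centrally symmetric convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if finitely many convex sets in $\R^n$ intersect in a centrally symmetric convex body $K$, then at most $2n$ of them intersect in a set of diameter at most $C\sqrt n\diam K$. This confirms, for symmetric bodies, a conjecture of B\'ar\'any, Katchalski and Pach from 1982, together with its dual, the conjectured quantitative Steinitz theorem. The same optimal factor is obtained for the Wills functional and for every intrinsic volume, where symmetry can be dispensed with by selecting $\varepsilon n$ more sets. We also deduce a sharp form of John's theorem for $k$-dimensional sections of symmetric bodies that uses only $2k$ contact points.
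\end{abstract}

\maketitle

\section{Introduction and notation}\label{sec:Intro}

B\'ar\'any, Katchalski and Pach proved in \cite{BKP82} two quantitative forms of Helly's theorem. Let $K_1,\dots,K_N\subseteq\R^n$ be closed convex sets whose intersection $K$ is a convex body, that is, compact with non-empty interior. For $\sigma\subseteq\{1,\dots,N\}$ write $K_\sigma=\bigcap_{j\in\sigma}K_j$. They showed that some $\sigma$ with $\#\sigma\leqslant 2n$ satisfies $|K_\sigma|\leqslant v(n)|K|$, where $|\cdot|$ is the volume, and that some $\sigma$ with $\#\sigma\leqslant 2n$ satisfies
$$
\diam K_\sigma\leqslant\delta(n)\diam K.
$$
The facets of the cube show that $2n$ cannot be lowered. They conjectured that one can take $v(n)=n^{Cn}$ and
\begin{equation}\label{eq:Conjecture}
\delta(n)=C\sqrt n .
\end{equation}
Throughout the paper, $C$ and $c$ are positive absolute constants, which may change from line to line.

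The conjecture on the volume was proved by Nasz\'odi \cite{N16}, and Brazitikos \cite{Br17a} improved the estimate by means of the Brascamp--Lieb inequality. For the diameter, the original bound $n^{2n}$ was lowered to $Cn^{11/2}$ by Brazitikos \cite{Br18}, to $(2n)^3$ by Ivanov and Nasz\'odi \cite{IN22}, and to $2n^2$ by Almendra-Hern\'andez, Ambrus and Kendall \cite{AAK23}. The last bound is the best that we know of in the literature.

When $K$ is centrally symmetric, choosing $n$ pairs of opposite half-spaces with maximal determinant gives a factor of order $n$ (see \cite[Corollary 2]{AAK23}). The factor $C_\alpha\sqrt n$ is known for $\alpha n$ pairs, for any $\alpha>1$, by work of Barvinok \cite{Bar14} and Brazitikos \cite{Br17b}. This takes more than $2n$ half-spaces, and $C_\alpha$ blows up as $\alpha\to1$. For much larger subfamilies see also \cite{DS21}. Our main result establishes \eqref{eq:Conjecture}, with the exact number $2n$, whenever $K$ is symmetric.

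\begin{thm}\label{thm:Diameter}
Let $K_1,\dots,K_N\subseteq\R^n$ be closed convex sets whose intersection $K$ is a centrally symmetric convex body. Then there is $\sigma$ with $\#\sigma\leqslant 2n$ such that
$$
\diam K_\sigma\leqslant C\sqrt n\,\diam K.
$$
\end{thm}

\begin{rmk}
The sets $K_j$ need not be symmetric, and in general the selection that we make is not symmetric either. We do not prove \eqref{eq:Conjecture} for non-symmetric $K$.
\end{rmk}

By polarity, this problem is tied to the theorem of Steinitz. It was shown in \cite{BKP82} that a polytope containing the Euclidean unit ball $B_2^n$ has at most $2n$ vertices whose convex hull contains $n^{-2n}B_2^n$. Ivanov and Nasz\'odi \cite{IN24} improved the radius to $\frac{1}{5n^2}$ and showed that it cannot exceed $\frac2{\sqrt n}$. The conjectured radius is $\frac c{\sqrt n}$ (see \cite[Conjecture 1.1]{IN24}), and we obtain it for symmetric polytopes.

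\begin{thm}\label{thm:Steinitz}
Let $Q=-Q\subseteq\R^n$ be a polytope containing $B_2^n$. Then $Q$ has at most $2n$ vertices whose convex hull contains $\frac{c}{\sqrt n}B_2^n$.
\end{thm}

Alonso-Guti\'errez and Brazitikos \cite{AB} estimated the size of the sections of a convex body in John's position by passing to the polytope that its contact points determine. That polytope may have of the order of $n^2$ facets, whereas a $k$-dimensional section can be bounded by $2k$ of them. The next theorem determines what becomes of John's inclusion $K\subseteq\sqrt nB_2^n$ when only this minimal number is kept. We write $G_{n,k}$ for the set of $k$-dimensional linear subspaces of $\R^n$.

\begin{thm}\label{thm:John}
Let $K\subseteq\R^n$ be a centrally symmetric convex body in John's position and let $F\in G_{n,k}$. Then there is a set $S$ of at most $2k$ contact points of $K$ such that
$$
\{x\in F\,:\,\langle x,u\rangle\leqslant1\ \text{ for all }u\in S\}\subseteq C\sqrt{kn}\,B_2^n .
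$$
For all $1\leqslant k\leqslant n$ there are $K$ and $F$ for which the radius cannot be smaller than $\frac12\sqrt{kn}$.
\end{thm}

\begin{rmk}
The case $k=n$ says that $B_2^n\subseteq Cn\conv S$. This confirms \cite[Conjecture 5]{AAK23} for symmetric sets of contact points.
\end{rmk}

In \cite{AB} the volume and the mean width are treated together through the Wills functional $\W(K)=\sum_{i=0}^nV_i(K)$, where $V_i$ is the $i$-th intrinsic volume. We prove a Helly-type theorem for it, again with the factor $\sqrt n$. Here symmetry is needed only to reach the exact number $2n$.

\begin{thm}\label{thm:Wills}
Let $K_1,\dots,K_N\subseteq\R^n$ be closed convex sets whose intersection $K$ is a convex body, and let $\lambda>0$ and $0<\varepsilon\leqslant1$. Then there is $\sigma$ with $\#\sigma\leqslant 2n+\lceil\varepsilon n\rceil$ such that
$$
\W(\lambda K_\sigma)\leqslant\W\big(C^{1/\varepsilon}\sqrt n\,\lambda K\big).
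$$
If in addition $K$ is centrally symmetric, there is $\sigma$ with $\#\sigma\leqslant2n$ such that
$$
\W(\lambda K_\sigma)\leqslant\W\big(C\sqrt n\,\lambda K\big).
$$
\end{thm}

A suitable choice of $\lambda$ isolates each intrinsic volume, from the mean width to the surface area and the volume.

\begin{thm}\label{thm:Intrinsic}
Let $K_1,\dots,K_N$, $K$ and $\varepsilon$ be as in Theorem \ref{thm:Wills}, and let $1\leqslant i\leqslant n$. Then there is $\sigma$ with $\#\sigma\leqslant 2n+\lceil\varepsilon n\rceil$ such that
$$
V_i(K_\sigma)^{1/i}\leqslant C^{1/\varepsilon}\sqrt n\,V_i(K)^{1/i}.
$$
If in addition $K$ is centrally symmetric, there is $\sigma$ with $\#\sigma\leqslant2n$ such that
$$
V_i(K_\sigma)^{1/i}\leqslant C\sqrt n\,V_i(K)^{1/i}.
$$
\end{thm}

\begin{rmk}
The set $\sigma$ may depend on $\lambda$, or on $i$. The order $\sqrt n$ is optimal in Theorems \ref{thm:Diameter}, \ref{thm:Wills} and \ref{thm:Intrinsic}, for every $i$ (see Section \ref{sec:Sharpness}). None of these results can be obtained by enclosing $K_\sigma$ in a homothet of $K$, as is done in \cite{IN22,AAK23}, because the ratio may have to be of order $n$ even for symmetric $K$ (see Section \ref{sec:John}).
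\end{rmk}

The proof of Theorem \ref{thm:Diameter} begins with $n+p$ pairs of opposite half-spaces, chosen to maximize a penalized determinant. Their intersection is small enough, but they exceed the budget by $2p$. Maximality forces a linear dependence among the normals that is spread over $k\geqslant8p$ of them, and this lets us discard one half-space from each of $k$ pairs. Doing so creates long spikes. We cut them off with at most $k/4$ new pairs, which the savings pay for.

The last step is an estimate in the spirit of Kashin \cite{K77} and Garnaev and Gluskin \cite{GG84}, except that the linear functionals must be taken from the given family. We choose them one at a time, as in the barrier method of Batson, Spielman and Srivastava \cite{BSS12}. Our potential is the volume of a Minkowski difference, an idea that comes from the work of Reis and Rothvoss \cite{RR26} on zonotopes. In the non-symmetric case we also use the logarithmic Laplace transform of $K$, which underlies the entropic barrier of \cite{BE19}, and a final application of Carath\'eodory's theorem as in \cite{N16}. The passage to the Wills functional rests on a variant of Lewis' lemma \cite{L78}. No attempt is made to optimize the constants.

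\section{Preliminaries}\label{sec:Preliminaries}

We write $\Vert\cdot\Vert_p$ for the $\ell_p$-norm and $h_L$ for the support function of a compact convex set $L$. For a subspace $X$, we denote by $P_X$ the orthogonal projection onto $X$ and by $B_X$ its Euclidean unit ball. The polar of a set $U$ is $U^\circ=\{x:\langle x,u\rangle\leqslant1\text{ for all }u\in U\}$, and $R(L)=\max_{x\in L}\Vert x\Vert_2$. Our general reference is \cite{Sch}.

\subsection{John's position}
A convex body $K\subseteq\R^n$ is in John's position if $B_2^n$ is its inscribed ellipsoid of largest volume. Its contact points are the points of $\partial K\cap S^{n-1}$. By John's theorem \cite{J48}, a symmetric body $K\supseteq B_2^n$ is in this position exactly when some contact points $u_j$ and weights $c_j>0$ satisfy
\begin{equation}\label{eq:John}
I_n=\sum_jc_j\,u_j\otimes u_j .
\end{equation}
Taking traces gives $\sum_jc_j=n$.

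\subsection{Intrinsic volumes and the Wills functional}
Intrinsic volumes are monotone, translation invariant and independent of the ambient space. The first one is $V_1(L)=\sqrt{2\pi}\,\E h_L(G)$, with $G$ a standard Gaussian vector. Hence $V_1$ is Minkowski additive, it does not increase under orthogonal projections, and
\begin{equation}\label{eq:Ball}
V_1(B_2^k)\leqslant\sqrt{2\pi k}.
\end{equation}
Hadwiger \cite{Ha75} proved that every compact convex set $L\subseteq\R^n$ satisfies
\begin{equation}\label{eq:Hadwiger}
\W(L)=\int_{\R^n}e^{-\pi d(x,L)^2}dx,
\end{equation}
where $d(x,L)$ is the Euclidean distance. McMullen \cite{Mc91} showed that the sequence $(i!\,V_i(L))_{i}$ is log-concave and that
\begin{equation}\label{eq:McMullen}
\W(L)\leqslant e^{V_1(L)}.
\end{equation}

\subsection{Zonoids}
A finite measure $\mu$ with compact support defines a zonoid $Z_\mu$ by $h_{Z_\mu}(x)=\int|\langle x,\nu\rangle|\,d\mu(\nu)$. All our zonoids are centered at the origin. Centered ellipsoids are zonoids. We have (see \cite[Section 5.3]{Sch})
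\begin{equation}\label{eq:Zonoid}
V_i(Z_\mu)=\frac{2^i}{i!}\int\Vert\nu_1\wedge\dots\wedge\nu_i\Vert_2\,d\mu(\nu_1)\cdots d\mu(\nu_i).
\end{equation}
In particular $V_1(Z_\mu)=2\int\Vert\nu\Vert_2\,d\mu$ and, by Hadamard's inequality,
\begin{equation}\label{eq:WillsZonotope}
\W\Big(\sum_j[-a_j,a_j]\Big)\leqslant\prod_j(1+2\Vert a_j\Vert_2).
\end{equation}
For a convex body $K$, let $\mathcal Z(K)$ be the family of zonoids that have a translate in $K$. It is compact, and convex with respect to Minkowski addition. We set
$$
\zeta(K)=\max\{V_1(Z)\,:\,Z\in\mathcal Z(K)\}.
$$

\subsection{Minkowski differences}
The Minkowski difference of two compact convex sets is $L\ominus E=\{x:x+E\subseteq L\}$. Let $L$ be a convex body with the origin in its interior, and let $S_L$ be its surface area measure. By Cauchy's formula,
\begin{equation}\label{eq:Cauchy}
|L+[-a,a]|=|L|+\int|\langle a,\nu\rangle|\,dS_L(\nu).
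\end{equation}
The set $L\ominus sE$ is the Wulff shape of the function $h_L-sh_E$, so Aleksandrov's variational lemma \cite[Lemma 7.5.3]{Sch} gives
\begin{equation}\label{eq:Aleksandrov}
\lim_{s\to0^+}\frac{|L|-|L\ominus sE|}{s}=\int h_E\,dS_L.
\end{equation}

\subsection{Log-concave random variables}
The following fact is classical.

\begin{lemma}\label{lem:LogConcave}
If $\xi\geqslant0$ has a log-concave density and mean $b$, then $\E e^{\xi/(2b)}\leqslant2$.
\end{lemma}

\begin{proof}
The tail $f(y)=\Pro(\xi>y)$ is log-concave and $f(0)=1$. Thus $\log f(y)+y/b$ is concave and vanishes at $0$. It follows that $f(y)-e^{-y/b}$ changes sign at most once, from positive to negative. Its integral over $[0,\infty)$ is zero, so its integral against the increasing function $e^{y/(2b)}$ is at most zero. Hence
$$
\E e^{\xi/(2b)}=1+\frac1{2b}\int_0^\infty e^{y/(2b)}f(y)\,dy\leqslant1+\frac1{2b}\int_0^\infty e^{-y/(2b)}dy=2.\qedhere
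$$
\end{proof}

\section{General setting}\label{sec:Setting}

This section contains the two lemmas that are common to the symmetric and the general case. The first replaces the sets $K_j$ by half-spaces without destroying symmetry.

\begin{lemma}\label{lem:Reduction}
Let $K_1,\dots,K_N$ be closed convex sets whose intersection $K$ is a convex body with the origin in its interior. Then there is a finite set $U\subseteq\R^n\setminus\{0\}$ such that $K\subseteq U^\circ\subseteq2K$ and each half-space $\{x:\langle x,u\rangle\leqslant1\}$, $u\in U$, contains some $K_j$. If $K=-K$, we can take $U=-U$.
\end{lemma}

\begin{proof}
Let $y\in\partial K$ be a point at which $K$ has a unique supporting half-space $\{x:\langle x,u(y)\rangle\leqslant1\}$. Such points are dense in $\partial K$. The point $y$ lies on the boundary of some $K_j$, and a half-space supporting $K_j$ at $y$ also supports $K$. By uniqueness, $K_j\subseteq\{x:\langle x,u(y)\rangle\leqslant1\}$.

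The vectors $u(y)$ lie in the bounded set $K^\circ$. So if $x\in\partial(2K)$ and $y$ is close enough to $x/2$, then $\langle x,u(y)\rangle>1$. By compactness, finitely many vectors $u(y)$ form a set $U$ such that $U^\circ$ misses $\partial(2K)$, and then $U^\circ\subseteq2K$. If $K=-K$, then $u(-y)=-u(y)$ and we may replace $U$ by $U\cup(-U)$.
\end{proof}

With $U$ as in the lemma, every $S\subseteq U$ yields a set $\sigma$ with $\#\sigma\leqslant\#S$ and $K_\sigma\subseteq S^\circ$. Our task is therefore to select $S$ so that $S^\circ$ is small. The second lemma provides the potential that guides this selection.

\begin{lemma}\label{lem:Potential}
Let $L=-L$ be a convex body in a Euclidean space, let $E=-E\neq\{0\}$ be a compact convex set in that space, and let $\alpha>0$. Define
$$
\Psi(L)=\max_{t\geqslant0}\,e^{\alpha t}|L\ominus tE|.
$$
Let $t$ be a maximizer, $L_t=L\ominus tE$ and $\mu=S_{L_t}/|L_t|$. Then
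\begin{enumerate}
\item[(i)] $tE\subseteq L$ and $|L|\leqslant\Psi(L)\leqslant e^{\alpha t}|L|$;
\item[(ii)] $\int h_E\,d\mu\geqslant\alpha$;
\item[(iii)] $\Psi(L+[-a,a])\geqslant\big(1+\int|\langle a,\nu\rangle|\,d\mu(\nu)\big)\Psi(L)$ for every vector $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $t\mapsto|L\ominus tE|$ is non-increasing, left-continuous and eventually zero, so the maximum is attained. Taking $t=0$ shows that $\Psi(L)\geqslant|L|>0$. Thus $L_t$ is a symmetric convex body contained in $L$. It contains the origin, which proves (i).

For $s>0$ we have $L_t\ominus sE=L\ominus(t+s)E$, so maximality gives $|L_t\ominus sE|\leqslant e^{-\alpha s}|L_t|$. Now (ii) follows from \eqref{eq:Aleksandrov}. Finally, $(L+[-a,a])\ominus tE$ contains $L_t+[-a,a]$, and (iii) follows from \eqref{eq:Cauchy}.
\end{proof}

\section{Diameter of intersections in the centrally symmetric case}\label{sec:Symmetric}

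Theorems \ref{thm:Diameter} and \ref{thm:Steinitz} are proved in this section. Both follow from the next proposition, whose second estimate will be used for the Wills functional.

\begin{prop}\label{prop:Symmetric}
Let $U=-U\subseteq\R^n$ be a finite set such that $K=U^\circ$ is bounded. Then there is $S\subseteq U$ with $\#S\leqslant2n$ such that
$$
R(S^\circ)\leqslant C\sqrt n\,R(K)\qquad\text{and}\qquad V_1(S^\circ)\leqslant C\sqrt n\,\zeta(K).
$$
\end{prop}

We first show that a subspace which is far from every coordinate axis contains a vector with many large coordinates and controlled $\ell_1$-norm.

\begin{lemma}\label{lem:Flat}
Let $W\subseteq\R^m$ be a subspace of dimension $p\geqslant1$ such that every diagonal entry of $P_W$ is at most $\frac1{100}$. Then there are $w\in W$ and $I\subseteq\{1,\dots,m\}$, with $k=\#I\geqslant8p$, such that
$$
|w_i|\geqslant1\quad\text{for all }i\in I,\qquad\text{and}\qquad\Vert w\Vert_1\leqslant3\sqrt{km}.
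$$
\end{lemma}

\begin{proof}
Let $q_i$ be the diagonal entries of $P_W$. Since $p=\sum_iq_i\leqslant m/100$, we have $k_0:=8p<m$. For $x\in\R^m$ let $x_1^*\geqslant\dots\geqslant x_m^*$ be the numbers $|x_i|$ in decreasing order. Since $(y-\theta)_+\leqslant y^2/(4\theta)$ for $y\geqslant0$ and $\theta>0$,
$$
\sum_{j\leqslant k_0}(x_j^*)^2\leqslant k_0\theta+\sum_{i=1}^m(x_i^2-\theta)_+\leqslant k_0\theta+\frac1{4\theta}\sum_{i=1}^mx_i^4 .
$$
Apply this with $\theta=\frac1{32}$ to a standard Gaussian vector $g$ in $W$, for which $\E g_i^4=3q_i^2\leqslant\frac3{100}q_i$. We get
$$
\E\sum_{j\leqslant k_0}(g_j^*)^2\leqslant\frac p4+\frac{24p}{100}<\frac p2=\frac12\,\E\Vert g\Vert_2^2 .
$$
Hence some $w\in W$ satisfies
\begin{equation}\label{eq:HeadTail}
\sum_{j\leqslant k_0}(w_j^*)^2<\sum_{j>k_0}(w_j^*)^2 .
\end{equation}
Let $k$ maximize $\sqrt j\,w_j^*$ over $k_0\leqslant j\leqslant m$, and rescale $w$ so that $w_k^*=1$. Let $I$ index the $k$ largest coordinates in absolute value. We have $w_j^*\leqslant\sqrt{k/j}$ for $j\geqslant k_0$, and so
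$$
\sum_{j>k_0}w_j^*\leqslant2\sqrt{km},\qquad\sum_{j>k_0}(w_j^*)^2\leqslant k\log\frac m{k_0}.
$$
By the Cauchy--Schwarz inequality and \eqref{eq:HeadTail},
$$
\sum_{j\leqslant k_0}w_j^*\leqslant\Big(k_0k\log\frac m{k_0}\Big)^{1/2}\leqslant\sqrt{km}.\qedhere
$$\end{proof}

The next lemma cuts off the spikes. For $y\in\R^m$ and a set of indices $I$, we denote by $y_I$ the projection of $y$ onto $\R^I$.

\begin{lemma}\label{lem:Spikes}
Let $U$ and $K$ be as in Proposition \ref{prop:Symmetric}, and let $A:\R^m\to\R^n$ be a linear map with $\Vert A^*u\Vert_2\leqslant10$ for all $u\in U$. Let $\{1,\dots,m\}=I\cup J$ be a partition with $k=\#I\geqslant8$, and assume that $X=A(\R^I)\neq\{0\}$. Set
$$
\zeta_X=\max\{V_1(P_XZ)\,:\,Z\in\mathcal Z(K)\},\qquad r=\lfloor k/4\rfloor,\qquad\Gamma=21e^{60}.
$$
Then there are $v_1,\dots,v_r\in U$ such that, for every $y\in\R^m$,
$$
\Vert P_XAy\Vert_2\leqslant\frac{\Gamma\zeta_X}{2k}\Big(\Vert y_I\Vert_1+\sqrt k\,\Vert y_J\Vert_2+\sum_{j=1}^r|\langle v_j,Ay\rangle|\Big).
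$$
\end{lemma}

\begin{proof}
Adding to $J$ new coordinates on which $A$ vanishes, we may assume that $\#J\geqslant2k$. Let $E=A^*(B_X)\subseteq\R^m$. This is a non-zero ellipsoid of dimension at most $k$, and $h_E(y)=\Vert P_XAy\Vert_2$.

We claim that every finite measure $\mu$ with compact support in $\R^m$ satisfies
\begin{equation}\label{eq:Test}
\max_{u\in U}\int|\langle A^*u,\nu\rangle|\,d\mu(\nu)\geqslant\frac2{\zeta_X}\int h_E\,d\mu .
\end{equation}
Indeed, the left-hand side is $\tau=\max_{u\in U}h_Z(u)$ for the zonoid $Z=AZ_\mu$. Thus $Z\subseteq\tau K$, and $2\int h_E\,d\mu=V_1(P_XZ)\leqslant\tau\zeta_X$.

We choose the vectors $v_j$ one at a time. Suppose that $v_1,\dots,v_l$ have been chosen, with $0\leqslant l\leqslant r$, and put $a_j=A^*v_j$. Let $Y_0\subseteq\R^J$ be the span of the projections of $E,a_1,\dots,a_l$ onto $\R^J$. Its dimension is at most $k+l<2k$. Take a subspace $Y$ of dimension $2k$ with $Y_0\subseteq Y\subseteq\R^J$, and consider in the $3k$-dimensional space $\R^I\oplus Y$ the convex body
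$$
L=[-1,1]^I+\sqrt k\,B_Y+\sum_{j=1}^l[-a_j,a_j].
$$
Let $\Psi_l=\Psi(L)$ be the potential of Lemma \ref{lem:Potential} in that space, with the set $E$ and $\alpha=\Gamma\zeta_X/2$. Any two choices of $Y$ differ by an orthogonal map that fixes $\R^I\oplus Y_0$ pointwise, so $\Psi_l$ does not depend on $Y$.

Suppose that $l<r$. We will find $v_{l+1}$ such that
\begin{equation}\label{eq:Growth}
\Psi_{l+1}\geqslant\Gamma\,\Psi_l.
\end{equation}
Let $\mu$ be the measure given by Lemma \ref{lem:Potential}, and let $P$ be the orthogonal projection onto $\R^I\oplus Y_0$. The range of $P$ contains $E$, so $h_E(P\nu)=h_E(\nu)$. Apply \eqref{eq:Test} to the image of $\mu$ under $P$. Together with Lemma \ref{lem:Potential}(ii), this gives $v_{l+1}\in U$ such that $a=A^*v_{l+1}$ satisfies
$$
\int|\langle Pa,\nu\rangle|\,d\mu(\nu)\geqslant\frac{2\alpha}{\zeta_X}=\Gamma .
$$
The vector $b=a-Pa$ lies in $\R^J$ and is orthogonal to $Y_0$. Since $Y\neq Y_0$, we may rotate $Y$, keeping $\R^I\oplus Y_0$ pointwise fixed, so that $b\in Y$. This rotates $\mu$ and does not change the last integral. The reflection $2P-I_m$ preserves $L$ and $E$, and therefore it preserves $\mu$. Hence
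$$
\int|\langle a,\nu\rangle|\,d\mu=\int\frac{|\langle Pa+b,\nu\rangle|+|\langle Pa-b,\nu\rangle|}{2}\,d\mu\geqslant\int|\langle Pa,\nu\rangle|\,d\mu\geqslant\Gamma .
$$
The same $Y$ is admissible at step $l+1$, so Lemma \ref{lem:Potential}(iii) gives \eqref{eq:Growth}.

The ball $\sqrt kB_Y$ contains a cube of side $\sqrt2$, so $\Psi_0\geqslant1$ and $\Psi_r\geqslant\Gamma^r$. Now let $L$ be the body at step $r$, and let $t$ be the corresponding maximizer. Every point of $L$ is within distance $\sqrt{2k}$ of $\sum_j[-a_j,a_j]$. By \eqref{eq:Hadwiger} and \eqref{eq:WillsZonotope},
$$
|L|\leqslant e^{2\pi k}\,\W\Big(\sum_{j=1}^r[-a_j,a_j]\Big)\leqslant e^{2\pi k}\,21^r .
$$
Thus $\Gamma^r\leqslant\Psi_r\leqslant e^{\alpha t}e^{2\pi k}21^r$. Since $r\geqslant k/8$, we get $\alpha t\geqslant60r-2\pi k\geqslant k$. By Lemma \ref{lem:Potential}(i), $\frac k\alpha E\subseteq L$. Comparing support functions at $y$ proves the lemma.
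\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Symmetric}]
Among all finite sequences $u_1,\dots,u_m$ in $U$, with repetitions allowed, choose one that maximizes
$$
100^{-m}\det M,\qquad\text{where } M=\sum_{i=1}^mu_i\otimes u_i .
$$
The maximum exists because $\det M$ grows at most polynomially in $m$. It is positive because $U$ spans $\R^n$. Appending a vector $u\in U$ multiplies $\det M$ by $1+\langle M^{-1}u,u\rangle$, and deleting $u_i$ multiplies it by $1-\langle M^{-1}u_i,u_i\rangle$. Hence
\begin{equation}\label{eq:Optimality}
\langle M^{-1}u,u\rangle\leqslant100\quad(u\in U),\qquad 1-\langle M^{-1}u_i,u_i\rangle\leqslant\frac1{100}\quad(1\leqslant i\leqslant m).
\end{equation}

Define $T:\R^n\to\R^m$ by $Tx=(\langle x,u_i\rangle)_{i=1}^m$, and let $A=M^{-1}T^*$. Then $AT=I_n$ and $\Vert A^*u\Vert_2^2=\langle M^{-1}u,u\rangle\leqslant100$ for $u\in U$. In particular, the ellipsoid $\mathcal E=\frac1{10}A(B_2^m)$ is contained in $K$.

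The space of linear dependences $W=\{w\in\R^m:\sum_iw_iu_i=0\}$ has dimension $p=m-n$, and $P_W=I_m-TM^{-1}T^*$. By \eqref{eq:Optimality}, the diagonal entries of $P_W$ are at most $\frac1{100}$. Taking traces gives $p\leqslant m/100$, and so $m\leqslant2n$.

If $p=0$, take $S=\{\pm u_1,\dots,\pm u_n\}$. Every $x\in S^\circ$ has $\Vert Tx\Vert_2\leqslant\sqrt n$, so $x=ATx\in10\sqrt n\,\mathcal E$. Both estimates follow, since $\mathcal E$ is a zonoid contained in $K$.

Assume now that $p\geqslant1$, and let $w$, $I$ and $k\geqslant8p$ be given by Lemma \ref{lem:Flat}. Since $U=-U$, we may change the signs of the $u_i$, and redefine $T$, $A$ and $w$ accordingly, so that $w_i\geqslant0$ for all $i$. Let $J$ be the complement of $I$. The space $X=A(\R^I)$ is non-zero, because $Ae_i=M^{-1}u_i\neq0$ by \eqref{eq:Optimality}. Let $v_1,\dots,v_r$ be given by Lemma \ref{lem:Spikes}, and set
$$
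S=\{u_i:i\in I\}\cup\{\pm u_i:i\in J\}\cup\{\pm v_1,\dots,\pm v_r\}.
$$
Then
$$
\#S\leqslant2m-k+2r\leqslant2n+2p-\frac k2\leqslant2n .
$$

Let $x\in S^\circ$ and $y=Tx$. We have $y_i\leqslant1$ for all $i$, and $\sum_iw_iy_i=0$. Therefore
$$
\Vert y_I\Vert_1\leqslant\sum_{i=1}^mw_i|y_i|=2\sum_{i=1}^mw_i(y_i)_+\leqslant2\Vert w\Vert_1\leqslant6\sqrt{km}.
$$
Moreover, $\Vert y_J\Vert_2\leqslant\sqrt m$ and $\sum_j|\langle v_j,x\rangle|\leqslant r\leqslant\sqrt{km}$. Since $Ay=x$, Lemma \ref{lem:Spikes} gives
$$
\Vert P_Xx\Vert_2\leqslant4\Gamma\zeta_X\sqrt{\frac mk}.
$$
On the other hand, $Ay_I\in X$, so $P_{X^\perp}x=P_{X^\perp}Ay_J\in10\sqrt m\,P_{X^\perp}\mathcal E$. We have shown that
\begin{equation}\label{eq:Inclusion}
S^\circ\subseteq\sqrt{2n}\Big(10\,P_{X^\perp}\mathcal E+\frac{4\Gamma\zeta_X}{\sqrt k}B_X\Big).
\end{equation}

Since $\dim X\leqslant k$, \eqref{eq:Ball} gives $V_1(B_X)\leqslant\sqrt{2\pi k}$, and hence $\zeta_X\leqslant V_1(P_XK)\leqslant\sqrt{2\pi k}\,R(K)$. Together with $\mathcal E\subseteq K$, this turns \eqref{eq:Inclusion} into the first estimate. For the second, apply $V_1$ to \eqref{eq:Inclusion} and use $V_1(P_{X^\perp}\mathcal E)\leqslant V_1(\mathcal E)\leqslant\zeta(K)$ and $\zeta_X\leqslant\zeta(K)$.
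\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Diameter}]
Place the center of $K$ at the origin and take $U=-U$ from Lemma \ref{lem:Reduction}. Then $R(U^\circ)\leqslant2R(K)=\diam K$. Proposition \ref{prop:Symmetric} gives $S$, and with it a set $\sigma$ with $\#\sigma\leqslant2n$, such that
$$
\diam K_\sigma\leqslant2R(S^\circ)\leqslant C\sqrt n\diam K.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Steinitz}]
Let $U$ be the set of vertices of $Q$. Then $U=-U$ and $U^\circ\subseteq B_2^n$. Proposition \ref{prop:Symmetric} gives at most $2n$ vertices forming a set $S$ with $S^\circ\subseteq C\sqrt nB_2^n$. As $S^\circ$ is bounded, the origin is interior to $\conv S$. Hence $\conv S=S^{\circ\circ}\supseteq\frac1{C\sqrt n}B_2^n$.
\end{proof}

\section{Contact points of sections of convex bodies in John's position}\label{sec:John}

We now deduce Theorem \ref{thm:John} from Proposition \ref{prop:Symmetric}, applied inside $F$.

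\begin{proof}[Proof of Theorem \ref{thm:John}]
Let $u_j$ and $c_j$ be as in \eqref{eq:John}. The vectors $-u_j$ are contact points too. Put $U=\{\pm P_Fu_j\}_j$. If $x\in F$ belongs to $U^\circ$, then
$$
\Vert x\Vert_2^2=\sum_jc_j\langle x,u_j\rangle^2\leqslant n .
$$
By Proposition \ref{prop:Symmetric}, some $2k$ or fewer elements of $U$ have a polar in $F$ of radius at most $C\sqrt k\sqrt n$. The corresponding contact points form the required set $S$.

For the lower bound, suppose first that $k<n$. Let $K=[-1,1]^n$, whose contact points are $\pm e_i$. Take $k+1$ disjoint blocks of coordinates, each of size $b=\lfloor\frac n{k+1}\rfloor\geqslant\frac n{4k}$. Let $F$ consist of the vectors that are constant on each block, vanish outside the blocks, and have coordinate sum zero. If $\#S\leqslant2k$, there are a block and a sign $\epsilon$ such that $\epsilon e_i\notin S$ for every $i$ in that block. Let $x\in F$ be equal to $\epsilon k$ on that block and to $-\epsilon$ on the others. Then $\langle x,u\rangle\leqslant1$ for all $u\in S$, and $\Vert x\Vert_2\geqslant k\sqrt b\geqslant\frac12\sqrt{kn}$.

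The case $k=n=1$ is trivial. For $k=n\geqslant2$, let $u_1,\dots,u_{n+1}$ be the vertices of a regular simplex inscribed in $S^{n-1}$, and let $K=\{\pm u_1,\dots,\pm u_{n+1}\}^\circ$. This body is in John's position, with contact points $\pm u_j$. A set $S$ of at most $2n$ of them omits some contact point $u$, and then $nu\in S^\circ$.
\end{proof}

\begin{rmk}
In the last example $K$ has width $2$ in the direction $u$, while $S^\circ$ has width at least $n$. Thus no homothet of $K$ with ratio smaller than $n/2$ in absolute value contains $S^\circ$.
\end{rmk}

\section{Mean width of intersections in the general case}\label{sec:General}

Here we prove the non-symmetric counterpart of the second estimate in Proposition \ref{prop:Symmetric}.

\begin{prop}\label{prop:General}
Let $U\subseteq\R^n\setminus\{0\}$ be a finite set such that $K=U^\circ$ is bounded, and let $0<\varepsilon\leqslant1$. Then there is $S\subseteq U$ with $\#S\leqslant2n+\lceil\varepsilon n\rceil$ such that
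$$
V_1(S^\circ)\leqslant C^{1/\varepsilon}\sqrt n\,\zeta(K).
$$
\end{prop}

\begin{proof}
For $u\in U$ let $s_u(x)=1-\langle x,u\rangle$, which is non-negative on $K$. For weights $c=(c_u)_{u\in U}$ with $c_u\geqslant0$, define
$$
Z(c)=\sum_uc_u[-u,u],\qquad\ell_c=\sum_uc_us_u,\qquad H(c)=\log\Big(\frac1{|K|}\int_Ke^{\ell_c(x)}dx\Big).
$$
The function $H$ is convex, non-decreasing in each weight, and $H(0)=0$. By Jensen's inequality it grows at least linearly. So $|Z(c)|e^{-H(c)}$ attains a positive maximum $\beta$ over the weights with at most $n$ non-zero entries, say at $c^0$. Comparing $c^0$ with $c^0/2$, and using $H(c^0/2)\leqslant H(c^0)/2$, we obtain
\begin{equation}\label{eq:InitialCost}
H(c^0)\leqslant2n\log2 .
\end{equation}
The volume of a zonotope is the sum of the volumes of the parallelotopes spanned by $n$ of its generating segments. Hence, if $c$ has at most $2n$ non-zero entries, then
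\begin{equation}\label{eq:VolumeCost}
|Z(c)|\leqslant\binom{2n}{n}\beta e^{H(c)}\leqslant4^n\beta e^{H(c)}.
\end{equation}

Let $\Gamma=(32e)^{1/\varepsilon}$, and consider the potential $\Psi$ of Lemma \ref{lem:Potential} with $E=B_2^n$ and $\alpha=\Gamma\zeta(K)$. We claim that, for any $c\geqslant c^0$, one weight can be increased so that $\Psi(Z(c))$ is multiplied by at least $\Gamma$, while $H(c)$ increases by at most $\log2$.

To see this, let $\mu$ be the measure that the lemma associates with $Z(c)$. Then $V_1(Z_\mu)\geqslant2\alpha$. Let $\xi$ be a random vector in $K$ with density proportional to $e^{\ell_c}$. Its mean $z$ is an interior point of $K$. Choose $u\in U$ to maximize $h_{Z_\mu}(u)/s_u(z)$, and call the maximum $\tau$. Then $z+\tau^{-1}Z_\mu\subseteq K$, so $2\alpha/\tau\leqslant\zeta(K)$, that is, $\tau\geqslant2\Gamma$.

Increase $c_u$ by $1/(2s_u(z))$. By Lemma \ref{lem:Potential}(iii), the potential is multiplied by at least $1+\tau/2\geqslant\Gamma$. The variable $s_u(\xi)$ is non-negative, has a log-concave density, and has mean $s_u(z)$. By Lemma \ref{lem:LogConcave}, the increase of $H$ is
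$$
\log\E\exp\Big(\frac{s_u(\xi)}{2s_u(z)}\Big)\leqslant\log2 .
$$
This proves the claim.

Starting from $c^0$, repeat this step $r=\lceil\varepsilon n\rceil\leqslant n$ times, and call the result $c$. It has at most $n+r$ non-zero entries, and $H(c)\leqslant3n\log2$ by \eqref{eq:InitialCost}. Let $t$ be a maximizer in the definition of $\Psi(Z(c))$. Since $\Psi(Z(c^0))\geqslant|Z(c^0)|\geqslant\beta$, \eqref{eq:VolumeCost} gives
$$
(32e)^n\beta\leqslant\Gamma^r\beta\leqslant\Psi(Z(c))\leqslant e^{\alpha t}\,32^n\beta .
$$
Thus $\alpha t\geqslant n$, and $\frac n\alpha B_2^n\subseteq Z(c)$.

Let $\ell_c$ attain its maximum over $K$ at $x_0$. Since $\ell_c\geqslant\frac12\ell_c(x_0)$ on $\frac12(x_0+K)$, we have $H(c)\geqslant\frac12\ell_c(x_0)-n\log2$. Hence $\ell_c(x_0)\leqslant8n\log2\leqslant6n$. The gradient of $\ell_c$ lies in the normal cone of $K$ at $x_0$. By Carath\'eodory's theorem, it is a non-negative combination of at most $n$ vectors $u\in U$ with $\langle x_0,u\rangle=1$.

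Let $S$ consist of these vectors and of those with $c_u>0$, so that $\#S\leqslant2n+r$. On $S^\circ$ we have $\ell_c\leqslant6n$, and $s_u\geqslant0$ whenever $c_u>0$. Therefore, for $x,y\in S^\circ$,
$$
\frac n\alpha\Vert x-y\Vert_2\leqslant h_{Z(c)}(x-y)=\sum_uc_u|s_u(x)-s_u(y)|\leqslant\ell_c(x)+\ell_c(y)\leqslant12n .
$$
So $S^\circ$ lies in a ball of radius $12\Gamma\zeta(K)$, and \eqref{eq:Ball} completes the proof.
\end{proof}

\section{The Wills functional and the intrinsic volumes of intersections}\label{sec:Wills}

To prove Theorems \ref{thm:Wills} and \ref{thm:Intrinsic}, we show that the Wills functional is governed by $V_1$ in a suitable position. This is the reason for stating the two propositions in terms of $\zeta(K)$. Let $\mathcal D$ be the set of symmetric matrices $D$ with $0\prec D\preceq I_n$.

\begin{lemma}\label{lem:Position}
For every convex body $K\subseteq\R^n$ there is $D\in\mathcal D$ with the following property. Every compact convex set $L$ with $V_1(DL)\leqslant\zeta(DK)$ satisfies $\W(L)\leqslant\W(eK)$.
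\end{lemma}

\begin{proof}
For a compact convex set $L$ and $D\in\mathcal D$, put $\Phi(L,D)=V_1(DL)-\log\det D$. Since $d(Dx,DL)\leqslant d(x,L)$, \eqref{eq:Hadwiger} and \eqref{eq:McMullen} give
\begin{equation}\label{eq:Upper}
\W(L)\leqslant\frac{\W(DL)}{\det D}\leqslant e^{\Phi(L,D)}.
\end{equation}
We claim that every zonoid $Z$ satisfies the reverse estimate
\begin{equation}\label{eq:Lower}
\min_{D\in\mathcal D}\Phi(Z,D)\leqslant\log\W(eZ).
\end{equation}

Write $Z=Z_\mu$ with $\mu$ on $S^{n-1}$. The minimum is attained at some $D$, because $\Phi(Z,D)\to\infty$ as $\det D\to0$. Let $G=D^{-1}$, and let $X$ be the sum of the eigenspaces of $D$ with eigenvalues less than $1$. Let $\rho$ be the image of the measure $2\Vert D\nu\Vert_2\,d\mu(\nu)$ under the map $\nu\mapsto D\nu/\Vert D\nu\Vert_2$, and set
$$
\Sigma=\int\theta\otimes\theta\,d\rho(\theta),\qquad\text{so that}\qquad\tr\Sigma=V_1(DZ).
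$$

For a symmetric matrix $B$, let $D_s=(D(I_n+sB)D)^{1/2}$. The derivative of $\Phi(Z,D_s)$ at $s=0$ is $\frac12\tr(B(\Sigma-I_n))$. We have $D_s\in\mathcal D$ for small $s>0$ if $B\preceq0$, and also if $B=P_XBP_X$. By minimality, the first case gives $\Sigma\preceq I_n$, and the second gives $P_X(\Sigma-I_n)P_X=0$. Hence $\Sigma$ is the identity on $X$ and leaves $X^\perp$ invariant. On $X^\perp$ the matrix $G$ is the identity.

Since $G\succeq I_n$, unit vectors $\theta_1,\dots,\theta_i$ satisfy $\Vert G\theta_1\wedge\dots\wedge G\theta_i\Vert_2\leqslant\det G$. By \eqref{eq:Zonoid} and the Cauchy--Binet formula,
\begin{align*}
\W(eZ)&=\sum_{i=0}^n\frac{e^i}{i!}\int\Vert G\theta_1\wedge\dots\wedge G\theta_i\Vert_2\,d\rho^{\otimes i}\\
&\geqslant\frac1{\det G}\sum_{i=0}^n\frac{e^i}{i!}\int\Vert G\theta_1\wedge\dots\wedge G\theta_i\Vert_2^2\,d\rho^{\otimes i}=\frac{\det(I_n+eG\Sigma G)}{\det G}.
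\end{align*}
The restriction of $I_n+eG\Sigma G$ to $X$ has determinant at least $e^{\dim X}(\det G)^2$. Its restriction to $X^\perp$ has determinant at least $e^{\tr\Sigma-\dim X}$, because $1+es\geqslant e^s$ for $0\leqslant s\leqslant1$. Thus $\W(eZ)\geqslant e^{\tr\Sigma}\det G=e^{\Phi(Z,D)}$, which is \eqref{eq:Lower}.

The function $\Phi$ is continuous, affine in $Z$ on the compact convex family $\mathcal Z(K)$, and convex in $D$ on $\mathcal D$. By the minimax theorem \cite{S58} and \eqref{eq:Lower},
$$
\inf_{D\in\mathcal D}\big(\zeta(DK)-\log\det D\big)=\max_{Z\in\mathcal Z(K)}\min_{D\in\mathcal D}\Phi(Z,D)\leqslant\log\W(eK).
$$
The infimum is attained, for the same reason as before. By \eqref{eq:Upper}, a minimizer has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Wills}]
Place the origin in the interior of $K$, at its center if $K$ is symmetric, and take $U$ from Lemma \ref{lem:Reduction}. Let $\gamma$ be the factor $C^{1/\varepsilon}\sqrt n$ of Proposition \ref{prop:General} or, in the symmetric case, the factor $C\sqrt n$ of Proposition \ref{prop:Symmetric}. Let $D$ be given by Lemma \ref{lem:Position} for the body $\gamma\lambda U^\circ$.

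Apply the relevant proposition to the set $D^{-1}U$, whose polar is $D(U^\circ)$. We get a set $S\subseteq U$ of the required cardinality with $V_1(D(S^\circ))\leqslant\gamma\,\zeta(D(U^\circ))$. By homogeneity, $L=\lambda S^\circ$ satisfies $V_1(DL)\leqslant\zeta(D(\gamma\lambda U^\circ))$. So the corresponding $\sigma$ satisfies
$$
\W(\lambda K_\sigma)\leqslant\W(\lambda S^\circ)\leqslant\W(e\gamma\lambda U^\circ)\leqslant\W(2e\gamma\lambda K).\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Intrinsic}]
The numbers $b_j=j!\,V_j(K)$, $0\leqslant j\leqslant n$, are positive and form a log-concave sequence. Let $s=b_{i-1}/b_i$. The sequence $(b_js^j)_j$ is log-concave and takes equal values at $i-1$ and $i$, so its maximum is $b_is^i$. With $t=is$ we obtain
$$
\W(tK)=\sum_{j=0}^nb_js^j\,\frac{i^j}{j!}\leqslant e^ib_is^i\leqslant(et)^iV_i(K).
$$
Let $\gamma$ be the factor in the relevant part of Theorem \ref{thm:Wills}, and apply that theorem with $\lambda=t/\gamma$. Then
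$$
\lambda^iV_i(K_\sigma)\leqslant\W(\lambda K_\sigma)\leqslant\W(tK)\leqslant(et)^iV_i(K).
$$
Hence $V_i(K_\sigma)^{1/i}\leqslant e\gamma\,V_i(K)^{1/i}$.
\end{proof}

\section{Sharpness of the estimates}\label{sec:Sharpness}

We close with the standard example showing that the order $\sqrt n$ cannot be improved (compare \cite{N16,IN22}). Let $U=-U\subseteq S^{n-1}$ be a finite set such that $K=U^\circ\subseteq2B_2^n$, and consider the half-spaces that define $K$.

Let $S\subseteq U$ be such that $\#S\leqslant3n$ and $S^\circ$ is bounded. Vaaler's theorem \cite{V79} states that every $n$-dimensional central section of a cube $[-1,1]^m$ has volume at least $2^n$. Applying it to the image of $x\mapsto(\langle x,u\rangle)_{u\in S}$, and then using the arithmetic-geometric mean inequality, we get
$$
|S^\circ|\geqslant|(S\cup(-S))^\circ|\geqslant2^n\det\Big(\sum_{u\in S}u\otimes u\Big)^{-1/2}\geqslant\Big(\frac2{\sqrt3}\Big)^n\geqslant1 .
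$$
Among convex bodies of given volume, the ball minimizes the diameter and each intrinsic volume \cite[Chapter 7]{Sch}. Since $|B_2^n|^{1/n}\leqslant\sqrt{2\pi e/n}$, it follows that
$$
\diam S^\circ\geqslant c\sqrt n\,\diam K\qquad\text{and}\qquad V_i(S^\circ)\geqslant V_i(c\sqrt n\,K)\quad(1\leqslant i\leqslant n).
$$
Summing over $i$ gives $\W(\lambda S^\circ)\geqslant\W(c\sqrt n\,\lambda K)$ for every $\lambda>0$. By polarity, the same example shows that the radius in Theorem \ref{thm:Steinitz} has the optimal order.

\end{document}
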